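\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Z{{\mathbf Z}}
\def\P{{\mathbf P}}
\def\A{{\mathbf A}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\NG}{\mathrm{NG}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\bg}{\mathbf{g}}

\begin{document}

\title[Cliques and bicliques in norm graphs]{The largest cliques and balanced bicliques in norm graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the largest cliques and the largest balanced complete bipartite subgraphs of the projective norm graphs $\NG(q,t)$. For every $t\geq 3$ and every large enough prime power $q$, the graph $\NG(q,t)$ contains $K_{s,s}$ if and only if $s\leq 2^{t-2}$. If moreover $q$ is odd, its clique number equals $2^{t-1}+1$. The earlier upper bounds were of order $(t-1)!$. Ours come from the rank of a Cauchy matrix, and the matching subgraphs are built from fixed points of compositions of quadratic rational maps. As an application, the maximum number of copies of $K_5$ in a $K_{3,3}$--free graph on $n$ vertices is shown to be of order $n^2$.
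\end{abstract}

\maketitle

\section*{Introduction}
K\H{o}v\'ari, S\'os and Tur\'an proved in \cite{KST} that a graph on $n$ vertices without a complete bipartite subgraph $K_{t,s}$ has $O(n^{2-1/t})$ edges. That this exponent is the right one for every $t$, once $s$ is large, was shown about forty years later by Koll\'ar, R\'onyai and Szab\'o \cite{KRS}, by means of the norm of an extension of finite fields. Their construction was refined by Alon, R\'onyai and Szab\'o \cite{ARS}, whose \emph{projective norm graph} $\NG(q,t)$ has about $\frac12 n^{2-1/t}$ edges and contains no $K_{t,(t-1)!+1}$.

These graphs have become a standard tool in extremal combinatorics, but little is known about which subgraphs they contain. The question matters in both directions. On the one hand, each graph which is absent from $\NG(q,t)$ for all large $q$ has Tur\'an number $\Omega(n^{2-1/t})$. In this way Ball and Pepe \cite{BP1} improved the lower bound for the Tur\'an number of $K_{5,5}$, by proving that this graph does not occur in $\NG(q,4)$. It is natural to ask whether larger values of $t$ yield similar progress for other graphs $K_{s,s}$. On the other hand, subgraphs which occur often give lower bounds in the generalised Tur\'an problem of Alon and Shikhelman \cite{AS}. This was one of the motivations of the study of subgraphs of norm graphs by Bayer, M\'esz\'aros, R\'onyai and Szab\'o \cite{BMRS}.

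For complete graphs and for balanced complete bipartite graphs, the bounds that we know of are far apart: the upper bounds on their size grow like $(t-1)!$, while the lower bounds are at best linear in $t$. We close both gaps. For $q$ large in terms of $t$, the largest $s$ such that $\NG(q,t)$ contains $K_{s,s}$ is exactly $2^{t-2}$, and, for $q$ odd, the clique number of $\NG(q,t)$ is exactly $2^{t-1}+1$. In comparison, a random graph of the same density has no clique on more than $2t+1$ vertices.

Both halves of the proof use the fact that the norm, although it has no nontrivial rational zero, splits into conjugate linear factors. For the upper bound, we divide by one of these factors and obtain a Cauchy matrix of small rank. For the lower bound, we observe that the points at which the Frobenius map agrees with a suitable quadratic rational map form a clique. A monodromy computation then provides a map for which there are as many such points as possible.

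In particular, the theorem of Ball and Pepe is the last of its kind: for $t\geq5$ and $q$ large, the graph $\NG(q,t)$ does not beat the probabilistic exponent for any $K_{s,s}$. In the positive direction, our cliques are numerous enough to show that a $K_{3,3}$--free graph on $n$ vertices can contain $\Omega(n^2)$ copies of $K_5$, which is best possible.

\subsection*{Outline of the article}
Section \ref{S1} collects the definitions and the two classical results that we use. The upper bounds are proved in Section \ref{S2}. The cliques are constructed in Section \ref{S3}, which leads to the main result, Theorem \ref{main}. Section \ref{S4} deals with $K_{3,3}$--free graphs.

\section{Prerequisites}\label{S1}

\subsection{Notations}
Throughout, $q$ is a power of a prime $p$ and $t\geq 3$ is an integer. We set
$$
d:=t-1,\qquad M:=2^d,\qquad r:=M+1 .
$$
We write $L:=\F_{q^d}$ and let $k$ be an algebraic closure of $L$. The norm from $L$ to $\F_q$ is
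$$
\N(X)=X\cdot X^q\cdots X^{q^{d-1}} .
$$
It is multiplicative, vanishes only at $0$, and satisfies $\N(X^q)=\N(X)$.

Graphs are simple and subgraphs need not be induced. For a graph $\Gamma$, we denote by $\omega(\Gamma)$ its clique number and by $b(\Gamma)$ the largest $s$ such that $\Gamma$ contains $K_{s,s}$. The maximum number of copies of a graph $T$ in an $H$--free graph on $n$ vertices is denoted by $\ex(n,T,H)$.

\subsection{Norm graphs}

\begin{defn}[Alon, R\'onyai, Szab\'o \cite{ARS}]
The \emph{projective norm graph} $\NG(q,t)$ has vertex set $L\times\F_q^{\times}$. Two distinct vertices $(X,x)$ and $(Y,y)$ are adjacent if
$$
\N(X+Y)=xy .
$$
\end{defn}

This graph has $n=q^{t-1}(q-1)$ vertices and $(\frac12+o(1))n^{2-1/t}$ edges as $q\to\infty$. The subgraph induced on $L\times\{1\}$ is the original norm graph of \cite{KRS}.

\subsection{Cauchy matrices}
Let $X_1,\ldots,X_s,Y_1,\ldots,Y_s$ be elements of a field such that no sum $X_i+Y_j$ is zero. Cauchy's determinant formula reads
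\begin{equation}\label{cauchy}
\det\left(\frac1{X_i+Y_j}\right)_{1\leq i,j\leq s}
=\frac{\prod_{i<j}(X_j-X_i)(Y_j-Y_i)}{\prod_{i,j}(X_i+Y_j)} .
\end{equation}
In particular, the matrix is invertible when the $X_i$ are pairwise distinct and the $Y_j$ are pairwise distinct.

\subsection{Rational points of varieties}
We need the Lang--Weil estimate in its usual affine form.

\begin{thm}[Lang, Weil \cite{LW}]\label{LWthm}
Let $V$ be an affine algebraic set over $\F_q$, defined by at most $m$ polynomials of degree at most $m$ in at most $m$ variables. If $V$ is geometrically irreducible of dimension $e$, then
$$
|\sharp V(\F_q)-q^e|\leq C\,q^{e-1/2},
$$
where $C$ depends only on $m$.
\end{thm}

\section{Forbidden bicliques}\label{S2}

\subsection{Earlier work on the question}
Since $\NG(q,t)$ contains no $K_{t,(t-1)!+1}$ (\cite{ARS}), it satisfies $b\leq (t-1)!$ and $\omega\leq (t-1)!+t$. For $t\geq4$ and $q$ large, Ball and Pepe \cite{BP1,BP2} also exclude $K_{t+1,(t-1)!-1}$, which gives
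$$
b\leq (t-1)!-2\qquad\textrm{and}\qquad \omega\leq (t-1)!+t-1 .
$$
In the other direction, Grosu \cite{Gr} found $K_{4,6}$ in $\NG(q,4)$ for a positive proportion of primes $q$, and this was extended in \cite{BMRS} to all prime powers coprime to $6$. For general $t$, the lower bound recorded in \cite{BMRS} is the presence of $K_{t,t-1}$.

\subsection{The rank argument}
Expanding a product of Frobenius conjugates in order to bound a rank is a familiar device, see for instance \cite{BM}, and the expansion of the whole norm into $2^{t-1}$ terms underlies \cite{BP1,BP2}. Here we leave one conjugate out.

\begin{thm}\label{upper}
For every prime power $q$,
$$
b(\NG(q,t))\leq 2^{t-2}\qquad\textrm{and}\qquad \omega(\NG(q,t))\leq 2^{t-1}+1 .
$$
\end{thm}

\begin{proof}
Let $(X_i,x_i)_{1\leq i\leq s}$ and $(Y_j,y_j)_{1\leq j\leq s}$ be the two sides of a copy of $K_{s,s}$. Since $\N(X_i+Y_j)=x_iy_j\neq0$, no sum $X_i+Y_j$ is zero. If $X_i=X_{i'}$, then $x_iy_1=x_{i'}y_1$, so the two vertices coincide. Thus the $X_i$ are pairwise distinct, and so are the $Y_j$.

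Dividing the adjacency relation by $X_i+Y_j$, we get
$$
\frac{x_iy_j}{X_i+Y_j}
=\prod_{a=1}^{d-1}\left(X_i^{q^a}+Y_j^{q^a}\right)
=\sum_{S\sqcup S'=\{1,\ldots,d-1\}}\ \Big(\prod_{a\in S}X_i^{q^a}\Big)\Big(\prod_{a\in S'}Y_j^{q^a}\Big).
$$
View both sides as $s\times s$ matrices over $L$. By (\ref{cauchy}), the left hand side has rank $s$. The right hand side is a sum of $2^{d-1}$ matrices of rank at most $1$. Hence $s\leq 2^{d-1}=2^{t-2}$.

Finally, a clique on $2^{t-1}+2$ vertices would contain $K_{s,s}$ with $s=2^{t-2}+1$.
\end{proof}

\begin{rem}
For $t=3$ this is the $K_{3,3}$--freeness proved in \cite{ARS}, and for $t=4$ it is the theorem of \cite{BP1}.
\end{rem}

\section{Construction of large cliques}\label{S3}

\subsection{Context}
Set $\varepsilon:=0$ if $q$ is odd and $\varepsilon:=1$ if $q$ is even, and let
$$
h(z):=z^2+\varepsilon z,\qquad\textrm{so that}\qquad h(z)-h(z')=(z-z')(z+z'+\varepsilon).
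$$
The group $\SL_2$ acts on $\P^1$ by M\"obius transformations. To a matrix
$g=\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right)$ in $\SL_2$ we attach the rational map of degree $2$
$$
\phi_g:=g\circ h:\ z\longmapsto\frac{\alpha h(z)+\beta}{\gamma h(z)+\delta}.
$$

\begin{defn}[The set $Z_g$]
For $g\in\SL_2(L)$, let $Z_g$ be the set of all $z\in L$ such that
\begin{equation}\label{frob}
(\gamma h(z)+\delta)\,z^q=\alpha h(z)+\beta .
\end{equation}
For $z\in Z_g$, set $c(z):=\N(\gamma h(z)+\delta)$.
\end{defn}

\begin{lem}\label{identity}
For every $z\in Z_g$ we have $c(z)\neq0$, and for distinct $z,z'\in Z_g$,
$$
\N(z+z'+\varepsilon)=c(z)\,c(z') .
$$
\end{lem}

\begin{proof}
If $\gamma h(z)+\delta$ were zero, then so would be $\alpha h(z)+\beta$ by (\ref{frob}), contradicting the invertibility of $g$. Thus $c(z)\neq0$ and $z^q=\phi_g(z)$. Using $\alpha\delta-\beta\gamma=1$, we obtain
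$$
(z-z')^q=\phi_g(z)-\phi_g(z')
=\frac{(z-z')(z+z'+\varepsilon)}{(\gamma h(z)+\delta)(\gamma h(z')+\delta)} .
$$
Now take norms and cancel $\N((z-z')^q)=\N(z-z')\neq0$.
\end{proof}

Our task is therefore to find $g$ such that $Z_g$ has $r$ elements. Over $k$, equation (\ref{frob}) and its conjugates become a cyclic system of $d$ equations, which we study first.

\subsection{Cycles of quadratic maps}\label{cycles}
In this subsection all schemes are over $k$, and the index $a$ runs over $\Z/d\Z$. Let $G:=(\SL_2)^d$, which is a smooth irreducible variety of dimension $3d$.

\begin{defn}[The scheme $I$]
A \emph{cycle} of $\bg=(g_0,\ldots,g_{d-1})\in G$ is a point $u=(u_a)$ of $(\P^1)^d$ such that
$$
u_{a+1}=\phi_{g_a}(u_a)\quad\textrm{for all } a .
$$
We denote by $I$ the closed subscheme of $G\times(\P^1)^d$ defined by these equations, and by $\pi:I\rightarrow G$ the projection.
\end{defn}

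A cycle is determined by any one of its coordinates. Hence two distinct cycles of the same $\bg$ differ in \emph{every} coordinate. The map $(\bg,u)\mapsto(\bg,u_0)$ identifies $I$ with the scheme of fixed points of
$$
f_{\bg}:=\phi_{g_{d-1}}\circ\cdots\circ\phi_{g_0}.
$$
For each $\bg$, this map has degree $M>1$, so its fixed points are the zeros of a nonzero binary form of degree $M+1=r$. The coefficients of this form are regular functions of $\bg$. Therefore $\pi$ is finite and flat of degree $r$.

Let $W$ be the variety of tuples $(\bg,u^{(1)},\ldots,u^{(r)})$ where $u^{(1)},\ldots,u^{(r)}$ are pairwise distinct cycles of $\bg$. We show that $W$ is irreducible by the classical method for Galois groups of enumerative problems (see Harris \cite{Ha}): we prove double transitivity and exhibit a transposition. This requires two lemmas.

\begin{lem}\label{irred}
\begin{enumerate}[(i)]
\item\label{one} The scheme $I$ is smooth and irreducible, and its projection to $(\P^1)^d$ is surjective.
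\item\label{two} The variety $I_2$ of triples $(\bg,u,u')$, where $u$ and $u'$ are distinct cycles of $\bg$, is irreducible.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B\subset\SL_2$ be the group of upper triangular matrices, which is the stabiliser of $\infty$. It is smooth and irreducible. Zariski locally on $\P^1$, there is a morphism $v\mapsto s(v)\in\SL_2$ with $s(v)\cdot\infty=v$. In terms of such local sections, the equation $u_{a+1}=g_a\cdot h(u_a)$ reads
$$
s(u_{a+1})^{-1}\,g_a\,s(h(u_a))\in B .
$$
Each $g_a$ occurs in exactly one equation. Thus $I\rightarrow(\P^1)^d$ is a Zariski locally trivial bundle with fibre $B^d$, which proves (\ref{one}).

Let $U\subset(\P^1)^d\times(\P^1)^d$ be the nonempty open set of pairs $(u,u')$ such that $h(u_a)\neq h(u'_a)$ for all $a$. On $U$ we also have $u_a\neq u_a'$ for all $a$. If $(\bg,u,u')\in I_2$, then $u_{a+1}\neq u'_{a+1}$ for all $a$, and hence $(u,u')\in U$. Over a point of $U$, the only condition on $g_a$ is that it sends the pair of distinct points $(h(u_a),h(u_a'))$ to the pair of distinct points $(u_{a+1},u'_{a+1})$.

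Locally on the variety of pairs $(v,v')$ of distinct points, there is a morphism to $\SL_2$ whose value sends $(\infty,0)$ to $(v,v')$: take as columns two vectors representing $v$ and $v'$, and divide the first by the determinant. The stabiliser of $(\infty,0)$ is the diagonal torus $T$. As above, $I_2\rightarrow U$ is then a locally trivial bundle with irreducible fibre $T^d$. This proves (\ref{two}).
\end{proof}

\begin{lem}\label{double}
There exists $\bg^*\in G$ which has exactly $r-1$ distinct cycles.
\end{lem}

\begin{proof}
Take $g_0=\cdots=g_{d-2}=1$. Let $H$ be the $d$--th iterate of $h$, and let $\nu$ be the M\"obius transformation defined by $g_{d-1}^{-1}$. Since $k$ is algebraically closed, $\nu$ can be chosen arbitrarily. The cycles correspond to the solutions in $\P^1(k)$ of
$$
H(z)=\nu(z),
$$
and we want exactly $M$ of them. We distinguish three cases.

\begin{enumerate}[(i)]
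\item Assume that $p$ is odd and does not divide $M-1$. Then $H(z)=z^M$. Take $\nu(z)=Mz-(M-1)$. The solutions are $\infty$ and the roots of
$$
P(z)=z^M-Mz+M-1 .
$$
A multiple root satisfies $z^{M-1}=1$, whence $0=P(z)=(M-1)(1-z)$ and $z=1$. This root is exactly double, because $P(1)=P'(1)=0$ and $P''(1)=M(M-1)\neq0$. Together with $\infty$, we get $M$ solutions.

\item Assume that $p$ is odd and divides $M-1$, so that it does not divide $M+1$. Take $\nu(z)=((M+1)z-M)/z$. Neither $0$ nor $\infty$ is a solution, and the solutions are the roots of
$$
P(z)=z^{M+1}-(M+1)z+M .
$$
A multiple root satisfies $z^M=1$, whence $0=P(z)=M(1-z)$ and $z=1$. This root is exactly double, because $P(1)=P'(1)=0$ and $P''(1)=M(M+1)\neq0$. Again we get $M$ solutions.

\item Assume that $p=2$. Then $H$ is an additive polynomial over $\F_2$ of the form $z+\eta z^2+\cdots+z^M$, and $H'=1$. Take $\nu(z)=z/(1+\lambda z)$ with $\lambda\in k\setminus\F_2$. Neither $1/\lambda$ nor $\infty$ is a solution, and the solutions are the roots of the polynomial of degree $M+1$
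$$
P(z)=(1+\lambda z)H(z)+z .
$$
We have $P'(z)=\lambda(H(z)+z)$. A multiple root therefore satisfies $H(z)=z$, whence $0=P(z)=\lambda z^2$ and $z=0$. This root is exactly double, because $P(z)\equiv(\lambda+\eta)z^2 \pmod{z^3}$ and $\lambda+\eta\neq0$. Once more we get $M$ solutions.\qedhere
\end{enumerate}
\end{proof}

\begin{prop}\label{monodromy}
The variety $W$ is irreducible of dimension $3d$. Its open subset $W^{\circ}$, on which no coordinate of any cycle equals $\infty$, is nonempty.
\end{prop}

\begin{proof}
\textit{Step 1.} The fibre $\pi^{-1}(\bg^*)$ has length $r$ and consists of $r-1$ points. Thus one of them has length $2$ and the $r-2\geq1$ others are reduced. The flat morphism $\pi$ is \'etale at the latter. Since $I$ is irreducible, the locus where $\pi$ is not \'etale has dimension less than $3d$. Hence the open set $G^{\circ}\subset G$ of points with $r$ distinct cycles is nonempty, and $k(I)/k(G)$ is a separable extension of degree $r$.

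Let $\Sigma\subset\mathfrak{S}_r$ be the Galois group of its normal closure. It is the monodromy group of the finite \'etale cover $\pi^{-1}(G^{\circ})\rightarrow G^{\circ}$. By Lemma \ref{irred}(\ref{two}), the part of $I_2$ lying over $G^{\circ}$ is irreducible. This means that $\Sigma$ is transitive on ordered pairs of distinct cycles.

\medbreak

\noindent\textit{Step 2.} Let $R$ be the completed local ring of $G$ at $\bg^*$, and let $K\supset k(G)$ be its field of fractions. The coordinate ring of $I\times_G\mathrm{Spec}\,R$ is the product of the completed local rings of $I$ at the points above $\bg^*$. Among these factors, $r-2$ are free of rank $1$ over $R$ and the last one is free of rank $2$. Since $I$ is smooth, the last one is a regular local ring, hence a domain. Therefore
$$
k(I)\otimes_{k(G)}K\cong K^{r-2}\times K',
$$
where $K'$ is a quadratic field extension of $K$, which is separable by Step 1. The Galois group of $K'/K$ thus yields a transposition in $\Sigma$. A doubly transitive group containing one transposition contains all of them, so $\Sigma=\mathfrak{S}_r$.

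\medbreak

\noindent\textit{Step 3.} The variety $W$ is the finite \'etale cover of $G^{\circ}$ whose fibres are the orderings of the $r$ cycles. By Step 2, its monodromy is transitive. So $W$ is smooth and connected, hence irreducible, and it has dimension $3d$.

By Lemma \ref{irred}(\ref{one}), the points of $I$ at which some $u_a$ equals $\infty$ form a proper closed subset. Its image in $G$ has dimension less than $3d$ and cannot contain $G^{\circ}$. Thus $W^{\circ}$ is nonempty.
\end{proof}

\subsection{Descent to the finite field}

\begin{prop}\label{count}
The number of tuples $(g,z_1,\ldots,z_r)$, where $g\in\SL_2(L)$ and $z_1,\ldots,z_r$ are distinct elements of $Z_g$, is
$$
q^{3d}+O(q^{3d-1/2}),
$$
where the implied constant depends only on $t$.
\end{prop}

\begin{proof}
Let $\sigma$ be the $\F_q$--linear map $z\mapsto z^q$ of $L$. The tuples correspond bijectively to the solutions $(\alpha,\beta,\gamma,\delta,z_1,\ldots,z_r,w)\in L^{r+5}$ of the system
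\begin{equation}\label{system}
\left\{
\begin{array}{l}
\alpha\delta-\beta\gamma=1,\\[2pt]
(\gamma h(z_i)+\delta)\,\sigma(z_i)=\alpha h(z_i)+\beta\qquad(1\leq i\leq r),\\[2pt]
w\prod_{i<j}(z_i-z_j)=1 .
\end{array}
\right.
\end{equation}
Write the unknowns and the equations in a basis of $L$ over $\F_q$. Since $\sigma$ is linear, we obtain an algebraic set $V\subset\A^{d(r+5)}$ over $\F_q$, for which the number and the degrees of the equations are bounded in terms of $t$ only. We have to estimate $\sharp V(\F_q)$.

The points of $V(k)$ are the solutions of (\ref{system}) in the ring $L\otimes_{\F_q}k$, with $\sigma$ replaced by $\sigma\otimes1$. The isomorphism of $k$--algebras
$$
L\otimes_{\F_q}k\longrightarrow k^d,\qquad x\otimes y\longmapsto\big(x^{q^a}y\big)_{a\in\Z/d\Z}
$$
is a linear change of coordinates, and it transforms $\sigma\otimes1$ into the shift $(u_a)_a\mapsto(u_{a+1})_a$.

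In the new coordinates, the first line of (\ref{system}) defines a point $\bg$ of $G$. The second line says that each $z_i\in k^d$ is a cycle of $\bg$. Indeed, the denominators cannot vanish, as in the proof of Lemma \ref{identity}. The third line determines $w$ and says that these cycles differ pairwise in every coordinate, which, for cycles, just means that they are distinct.

Thus $V$ is isomorphic over $k$ to $W^{\circ}$. By Proposition \ref{monodromy}, it is geometrically irreducible of dimension $3d$, and Theorem \ref{LWthm} applies.
\end{proof}

\subsection{The clique and biclique numbers}
We can now match the bounds of Theorem \ref{upper}.

\begin{thm}\label{main}
For every $t\geq3$ there exists $q_0(t)$ such that the following holds for every prime power $q\geq q_0(t)$.
\begin{enumerate}[(i)]
\item\label{mb} The graph $\NG(q,t)$ contains $K_{s,s'}$ whenever $s+s'\leq 2^{t-1}+1$, and
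$$
b(\NG(q,t))=2^{t-2}.
$$
\item\label{mc} If $q$ is odd, then
$$
\omega(\NG(q,t))=2^{t-1}+1 .
$$
\end{enumerate}
Moreover, as $q\to\infty$ through odd prime powers, the number of cliques with $r=2^{t-1}+1$ vertices is at least $(1-o(1))\,q^{3(t-1)}/r!$.
\end{thm}

\begin{proof}
By Proposition \ref{count}, for $q$ large enough there exist $g\in\SL_2(L)$ and a set $Z\subset Z_g$ with $r$ elements. Let $Z=Z_1\sqcup Z_2$ be any partition. By Lemma \ref{identity}, every vertex $(z,c(z))$ with $z\in Z_1$ satisfies the adjacency relation with every vertex $(z'+\varepsilon,c(z'))$ with $z'\in Z_2$. Two such vertices are always distinct. This is clear for $q$ odd. For $q$ even, $z=z'+1$ would give $0=\N(z+z'+1)=c(z)c(z')$, which is impossible. Together with Theorem \ref{upper}, this proves (\ref{mb}).

If $q$ is odd, then $\varepsilon=0$ and Lemma \ref{identity} shows that
$$
\{(z,c(z))\ |\ z\in Z\}\qquad\textrm{and}\qquad\{(z,-c(z))\ |\ z\in Z\}
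$$
are two distinct cliques with $r$ vertices. Together with Theorem \ref{upper}, this proves (\ref{mc}).

It remains to count. The matrix $g$ sends $h(z)$ to $z^q$ for all $z\in Z$, and the $r\geq3$ points $z^q$ are distinct. Hence $Z$ determines $g$ up to sign, and each set $Z$ arises from at most $2\cdot r!$ of the tuples counted in Proposition \ref{count}. Each set $Z$ gives two cliques, and different sets give different cliques. The estimate follows.
\end{proof}

Table \ref{tab} compares these values with the upper bounds recalled in Section \ref{S2}.

\begin{table}[!h]
\centering
\begin{tabular}{|c||c|c||c|c|}
\hline
$t$ & $b$ & Earlier upper & $\omega$ & Earlier upper\\
 & & bound on $b$ & ($q$ odd) & bound on $\omega$\\
\hline
3 & 2 & 2 & 5 & 5\\
\hline
4 & 4 & 4 & 9 & 9\\
\hline
5 & 8 & 22 & 17 & 28\\
\hline
6 & 16 & 118 & 33 & 125\\
\hline
7 & 32 & 718 & 65 & 726\\
\hline
8 & 64 & 5038 & 129 & 5047\\
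\hline
\end{tabular}
\medbreak
\caption{Biclique and clique numbers of $\NG(q,t)$ for large $q$.}
\label{tab}
\end{table}

The deletion method (see \cite{ES}) yields $K_{s,s}$--free graphs with $\Omega(n^{2-2/(s+1)})$ edges. We can now list the cases in which norm graphs do better.

\begin{cor}
Let $t\geq3$ and $q\geq q_0(t)$. Assume that $\NG(q,t)$ is $K_{s,s}$--free and that $2-1/t>2-2/(s+1)$. Then either $t=3$ and $s\in\{3,4\}$, or $t=4$ and $s\in\{5,6\}$.
\end{cor}

\begin{proof}
By Theorem \ref{main}, the hypotheses amount to $2^{t-2}+1\leq s\leq 2t-2$. This range is empty for $t\geq5$.
\end{proof}

\subsection{Explicit examples}
The proof above does not exhibit the matrix $g$. For infinitely many $q$, extremal subgraphs can be written down directly.

Assume that $q\equiv2\pmod{M-1}$. Then $q^d\equiv1\pmod{M-1}$, so the set
$$
Z:=\{z\in L\ |\ z^M=z\}
$$
has $M$ elements, and $z^q=z^2$ on $Z$. For distinct $z,z'\in Z$ we get $z+z'=(z-z')^{q-1}$, and hence $\N(z+z')=1$. Thus $Z\times\{1\}$ is a clique with $2^{t-1}$ vertices. For these $q$, the equality $b=2^{t-2}$ therefore holds already in the original norm graph of \cite{KRS}.

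Assume more specifically that $q=2^e$ with $e>1$ and $e\equiv1\pmod d$. Pick $\theta\in L\setminus Z$ and set $w_z:=1/(z+\theta)$. Since $w_z+w_{z'}=(z+z')w_zw_{z'}$, the vertices $(w_z,\N(w_z))$ for $z\in Z$, together with $(0,1)$, form a clique. So $\omega=2^{t-1}+1$ for these even values of $q$ as well.

\begin{rem}
We do not determine the clique number for the other even $q$. For them, Theorem \ref{upper} and Theorem \ref{main}(\ref{mb}) apply, but the shift by $\varepsilon$ in Lemma \ref{identity} produces bicliques rather than cliques.
\end{rem}

\section{Application to cliques in $K_{3,3}$--free graphs}\label{S4}

Alon and Shikhelman \cite{AS} proved that $\ex(n,K_3,K_{3,3})=\Theta(n^2)$. For $m\geq4$, they determined the order of $\ex(n,K_m,K_{t,s})$ when $t\geq 2m-2$ and $s>(t-1)!$. For $m=4$, the first condition was weakened to $t\geq4$ in \cite{BMRS}. Ma, Yuan and Zhang \cite{MYZ} treated all $m\leq t+1$, provided that $s$ is large enough. These results do not cover $K_{3,3}$ when $m\geq4$. Since $K_6$ contains $K_{3,3}$, the only values to consider are $m=4$ and $m=5$.

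\begin{thm}\label{K33}
We have
$$
\ex(n,K_4,K_{3,3})=\Theta(n^2)\qquad\textrm{and}\qquad\ex(n,K_5,K_{3,3})=\Theta(n^2).
$$
More precisely, these numbers are at least $(\frac1{24}-o(1))n^2$ and $(\frac1{120}-o(1))n^2$ respectively.
\end{thm}

\begin{proof}
In a $K_{3,3}$--free graph, the vertices of a triangle have at most two common neighbours. Hence a triangle lies in at most two copies of $K_4$ and in at most one copy of $K_5$. The upper bounds thus follow from Lemma \ref{triangles} below.

For the lower bounds, let $q$ be the largest odd prime with $q^3\leq n$. By the prime number theorem, $q^3=(1-o(1))n$. The graph $\NG(q,3)$ has at most $n$ vertices and is $K_{3,3}$--free. By Theorem \ref{main}, it contains at least $(1-o(1))q^6/120$ copies of $K_5$. No two of them share a triangle, so they contain five times as many distinct copies of $K_4$. It remains to add isolated vertices.
\end{proof}

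The last lemma is a special case of a bound in \cite{AS}. We include its short proof.

\begin{lem}\label{triangles}
A $K_{3,3}$--free graph on $n$ vertices contains $O(n^2)$ triangles.
\end{lem}

\begin{proof}
Any three vertices have at most two common neighbours, so $\sum_v\binom{\deg v}{3}\leq2\binom n3$, and hence $\sum_v(\deg v)^3=O(n^3)$. The neighbourhood of a vertex $v$ spans a $K_{2,3}$--free graph, which has $O((\deg v)^{3/2})$ edges by \cite{KST}. Up to a constant factor, the number of triangles is therefore at most
$$
\sum_v(\deg v)^{3/2}\leq n^{1/2}\Big(\sum_v(\deg v)^3\Big)^{1/2}=O(n^2),
$$
by the Cauchy--Schwarz inequality.
\end{proof}

\end{document}
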